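# Gaussian filters at positive temperature: Applications to the global Markov property, recovery, entanglement, and ground states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the conditional mutual information
$$
I(A:C|B)=S(\rho_{AB})+S(\rho_{BC})-S(\rho_B)-S(\rho_{ABC})
$$
of the Gibbs state of a quantum spin system whose sites are divided into three regions. In every dimension and at every positive temperature, we bound it by $\min\{|A|,|C|\}^2$ times a stretched exponential in the distance between $A$ and $C$. This establishes the global Markov property, although not with the conjectured purely exponential rate. The proof uses two Gaussian filters, one on the terms of the Hamiltonian and one on the Petz recovery map. We apply the result to the recovery of erased regions, to thermal entanglement, and to gapped ground states.

## 1 Introduction

Classical Gibbs measures with finite-range interactions are Markov: two regions become independent once the spins in a separating layer are fixed. Gibbs states of commuting quantum Hamiltonians share this property, in the form $I(A:C|B)=0$ whenever $B$ separates $A$ from $C$ [5]. Without commutativity one can only hope that $I(A:C|B)$ is small when $B$ is thick. By the theorem of Fawzi and Renner [9], this means that $A$ can be erased and then rebuilt by acting on $B$ alone.

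Whether this holds for *large* regions at *all* temperatures is a well-known question. One asks for a bound
$$
I(A:C|B)\le \operatorname{poly}(|A|,|C|)\,\varepsilon\big(d(A,C)\big),\qquad A\sqcup B\sqcup C=\Lambda, \tag{1}
$$
where $\varepsilon$ decays faster than any power. This is called the global Markov property. A bound of this type is a hypothesis in the work of Brandão and Kastoryano on preparing thermal states [4]. Kuwahara and Saito conjectured (1) with exponential $\varepsilon$ [17].

For spin chains, (1) was proved with a stretched exponential by Kato and Brandão [14] and with an exponential by Kuwahara [16]. In higher dimensions there are results at high temperature, or under commutativity, clustering or mixing assumptions [2, 3, 15]. At arbitrary temperature, Kuwahara [16] obtained exponential decay with a prefactor exponential in $|A|+|C|$. Chen and Rouzé [7] reduced the exponent to a multiple of $\min\{|A|,|C|\}$ and left (1) open. The work on this question known to us dates from 2025 or earlier. Its bounds for general temperature say nothing when $A$ and $C$ are two macroscopic parts of a box in dimension two or more.

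Here we prove (1) in every dimension and at every positive temperature, with a stretched exponential $\varepsilon$. We do not obtain the purely exponential rate.

Our starting point is an idea of Bachmann, Du, Fraas and Wessel [1]. They smear an interaction term by term with a Gaussian filter, giving up exact spectral properties in exchange for exponential locality. They also let the length scale depend on the distance to the region of interest, which removes volume factors. In [1] the width of the filter is matched to a spectral gap. We match it to the temperature. The filtered terms are then exponentially localized, they still add up to the Hamiltonian, and their evolution in imaginary time is bounded.

The Gibbs variational principle bounds $I(A:C|B)$ by the energy that a recovery map injects at the outer edge of $B$. For the filtered terms, we show that this energy is *linear* in the information about $A$ carried by the sites near that edge. Averaging over a random edge turns this into a differential inequality, which gives the decay.

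After fixing notation in Section 2, we construct the filtered energy density in Section 3. Section 4 introduces the Gaussian recovery map and contains the main estimate. The global Markov property is stated and proved in Section 5, and Section 6 collects consequences.

## 2 Mathematical setup

Let $\Lambda$ be a finite subset of $\mathbb Z^D$ or of a $D$-dimensional discrete torus, with the $\ell^\infty$ distance $d$. The ball $Y_x(r)=\{y\in\Lambda: d(x,y)\le r\}$ has at most $(2r+1)^D$ sites. Each site carries the space $\mathbb C^q$, and $\mathcal A_X$ is the algebra of operators supported in $X$. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms, and $\langle O,O'\rangle=\operatorname{Tr}(O^*O')$. Juxtaposition of regions denotes their union.

The Hamiltonian is $H=\sum_{Z\subset\Lambda}\Phi(Z)$, where $\Phi(Z)=\Phi(Z)^*\in\mathcal A_Z$ and
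$$
\sup_{x\in\Lambda}\sum_{Z\ni x}\|\Phi(Z)\|\,e^{b\operatorname{diam}Z}\le J \tag{2}
$$
for some $b>0$ and $J\ge1$. Its Gibbs state is $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$, with marginals $\rho_X$. We take $\beta\ge1$, since a smaller $\beta$ can be absorbed into $\Phi$. The symbols $\mathcal C$ and $c$ denote positive constants that depend only on $D,q,b,J$ and may change between occurrences.

The dynamics $\tau_t(O)=e^{itH}Oe^{-itH}$ obeys a Lieb–Robinson bound [18, 12, 20]. The following form is contained in [1, Lemma 1].

**Lemma 1 (Lieb–Robinson bound).** *There is $v>0$, depending only on $D,b,J$, such that for disjoint $X,X'\subset\Lambda$ and for $O\in\mathcal A_X$, $O'\in\mathcal A_{X'}$,*
$$
\|[\tau_t(O),O']\|\le 2|X|\,\|O\|\,\|O'\|\,e^{\frac b2\left(v|t|-d(X,X')\right)}.
$$

We use strong subadditivity [19] and the equivalent fact that the relative entropy $S(\sigma\|\sigma')=\operatorname{Tr}\sigma(\log\sigma-\log\sigma')$ does not increase under channels. For every state $\sigma$ on $\Lambda$,
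$$
0\le S(\sigma\|\rho)=\beta\operatorname{Tr}H(\sigma-\rho)-S(\sigma)+S(\rho). \tag{3}
$$

A nonempty region $A$ is fixed throughout. For $X\subset A^c$, let $S(A|X)=S(\rho_{AX})-S(\rho_X)$ and
$$
F(X)=S(A|X)-S(A|A^c)=I(A:A^c\setminus X\,|\,X).
$$
This is the quantity to be estimated. By strong subadditivity, $F$ is non-increasing in $X$, and $0\le F\le 2|A|\log q$.

**Lemma 2.** *For all $X\subset\Lambda$, we have $\|\log\rho_X\|\le(2\beta J+\log q)|X|$.*

*Proof.* Let $\psi$ be a pure state on $X$. By monotonicity, $-\operatorname{Tr}\psi\log\rho_X\le S(\psi\otimes\rho_{X^c}\|\rho)$. Evaluate the right side with (3). Only terms of $H$ that meet $X$ contribute to the energy difference, which is therefore at most $2J|X|$. The entropy difference is $S(\rho)-S(\rho_{X^c})\le|X|\log q$. ∎

## 3 The filtered energy density

Write $H=\sum_x h_x$ with $h_x=\sum_{Z\ni x}\Phi(Z)/|Z|$, so that $\|h_x\|\le J$. Define
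$$
\phi_\beta(t)=\frac{1}{\sqrt\pi\,\beta}\,e^{-t^2/\beta^2},\qquad 
\tilde h_x=\int dt\,\phi_\beta(t)\,\tau_t(h_x).
$$
Since $\int\phi_\beta=1$ and $\tau_t(H)=H$, we still have $H=\sum_x\tilde h_x$.

**Lemma 3.** *Let $x\in\Lambda$ and $\ell\ge\beta$. There is a self-adjoint $g_{x,\ell}$ supported in $Y_x(\ell)$, with $\|g_{x,\ell}\|\le J$, such that*
$$
\|\tilde h_x-g_{x,\ell}\|\le\eta(\ell):=\mathcal C e^{-c\ell/\beta}. \tag{4}
$$
*Moreover, for all $T\in\mathcal A_\Lambda$,*
$$
\|T g_{x,\ell}\,\rho^{1/2}\|_2\le 2J\,\|T\rho^{1/2}\|_2+\eta(\ell)\,\|T\|. \tag{5}
$$

*Proof.* Let $g_{x,\ell}$ be the Haar average of $U\tilde h_xU^*$ over unitaries $U$ supported outside $Y_x(\ell)$. Then $\|\tilde h_x-g_{x,\ell}\|\le\sup_U\|[\tilde h_x,U]\|$.

For $|t|\le\ell/(4v)$, apply Lemma 1 to the terms of $h_x$ with $\operatorname{diam}Z\le\ell/2$, and apply (2) to the others. This gives
$$
\|[\tau_t(h_x),U]\|\le 2Je^{-b\ell/8}+2Je^{-b\ell/2}.
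$$
The remaining times contribute at most $2Je^{-\ell^2/(4v\beta)^2}$ to the integral. As $\ell\ge\beta\ge1$, this proves (4).

Shifting the contour of integration gives
$$
\rho^{-1/2}\tilde h_x\rho^{1/2}=\int dt\,\phi_\beta(t+i\beta/2)\,\tau_t(h_x),
$$
which has norm at most $e^{1/4}J\le 2J$. Hence $\|T\tilde h_x\rho^{1/2}\|_2\le2J\|T\rho^{1/2}\|_2$, and (5) follows from (4). ∎

**Remark 4.** The bound (5) says that a filtered term cannot make an unlikely event much more likely. For unfiltered terms, the norm of $\rho^{-1/2}h_x\rho^{1/2}$ need not stay bounded with the volume when $D\ge2$ and $\beta$ is large. Gaussian filtering of the terms of a Hamiltonian goes back to Hastings [10]. Its use to control imaginary time is classical, and it is central in [6, 7].

## 4 The Gaussian recovery map

For $X\subset A^c$ and $z\in\mathbb C$, let
$$
W_X(z)=\rho_{AX}^{\,z}\,\rho_X^{-z}\in\mathcal A_{AX}.
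$$
This operator is unitary if $\operatorname{Re}z=0$, and
$$
\operatorname{Tr}_A\big(W_X(z)^*W_X(z)\big)=\mathbf 1\qquad\text{if }\operatorname{Re}z=\tfrac12. \tag{6}
$$
We define the *Gaussian recovery map* by
$$
\mathcal R_X(\sigma)=\int dt\,\phi_1(t)\;W_X(\tfrac12+it)\,(\mathbf 1_A\otimes\sigma)\,W_X(\tfrac12+it)^*.
$$
By (6) it is a channel from $X$ to $AX$, and $\mathcal R_X(\rho_X)=\rho_{AX}$. It is an average of rotated Petz maps [21, 24, 13], taken here with a Gaussian weight.

Let $\omega_X=(\mathcal R_X\otimes\mathrm{id})(\rho_{A^c})$. This state agrees with $\rho$ on $AX$, and it agrees with $\rho$ on the complement of $AX$. Only terms that cross the edge of $AX$ can therefore change its energy.

**Proposition 5.** *For all $X\subset A^c$,*
$$
F(X)\le\beta\operatorname{Tr}H(\omega_X-\rho).
$$

*Proof.* Let $X'=A^c\setminus X$. Monotonicity under $\mathcal R_X$ gives
$$
S(\omega_X\,\|\,\rho_{AX}\otimes\rho_{X'})\le S(\rho_{A^c}\,\|\,\rho_X\otimes\rho_{X'}).
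$$
Since $\omega_X$ has marginals $\rho_{AX}$ and $\rho_{X'}$, this reads
$$
S(\omega_X)\ge S(\rho_{AX})+S(\rho_{A^c})-S(\rho_X)=S(\rho)+F(X).
$$
Now apply (3). ∎

The same use of (3), with a product trial state, gives the thermal area law of [26].

To estimate the crossing terms we need some complex analysis. Let $\mathbb S=\{0\le\operatorname{Re}z\le\frac12\}$, and let $m$ be the measure on $\partial\mathbb S$ given by
$$
dm=\frac{\pi\,dt}{\sinh^2(\pi t)}\ \text{ at } z=it,\qquad dm=\frac{\pi\,dt}{\cosh^2(\pi t)}\ \text{ at } z=\tfrac12+it.
$$

**Lemma 6.** *Let $f$ be entire and bounded on $\mathbb S$. Assume $f(0)=0$ and $\operatorname{Re}f\ge0$ on $\partial\mathbb S$. Then*
$$
f'(0)=\int_{\partial\mathbb S}\operatorname{Re}f\,dm
\qquad\text{and}\qquad
\Big|\int dt\,\phi_1(t)f(\tfrac12+it)\Big|\le\mathcal C f'(0).
$$

*Proof.* The function $t\mapsto\operatorname{Re}f(it)$ has a minimum at $0$. Hence $f'(0)$ is real and $\operatorname{Re}f(it)=O(t^2)$. For $0<\theta<\frac12$, the Poisson formula for the strip is
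$$
\operatorname{Re}f(\theta)=\int dt\left[\frac{\sin(2\pi\theta)\operatorname{Re}f(it)}{\cosh2\pi t-\cos2\pi\theta}+\frac{\sin(2\pi\theta)\operatorname{Re}f(\frac12+it)}{\cosh2\pi t+\cos2\pi\theta}\right].
$$
Divide by $\theta$ and let $\theta\downarrow0$. Dominated convergence gives the first claim.

The second claim rests on Julia's lemma, whose proof we include. Put $\lambda=f'(0)$. If $\lambda=0$, then $f\equiv0$ by the first claim. Otherwise $\operatorname{Re}f>0$ inside $\mathbb S$, and we consider
$$
u(z)=\operatorname{Re}\Big(\frac1{f(z)}-\frac\pi\lambda\cot\pi z\Big).
$$
The poles at $0$ cancel. Away from $0$, the function $\cot\pi z$ is bounded on $\mathbb S$ and purely imaginary on $\partial\mathbb S$. So $u$ is harmonic inside the strip, bounded below, and has nonnegative lower limit at every boundary point. By the minimum principle, $u\ge0$. Since $\operatorname{Re}\cot\pi(\frac14+it)=1/\cosh2\pi t$, we obtain
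$$
|f(\tfrac14+it)|\le\frac\lambda\pi\cosh2\pi t.
$$
Finally, move the contour from $\operatorname{Re}z=\frac12$ to $\operatorname{Re}z=\frac14$:
$$
\int dt\,\phi_1(t)f(\tfrac12+it)=\int dt\,\phi_1(t+\tfrac i4)f(\tfrac14+it).
$$
The Gaussian is integrable against $\cosh2\pi t$, which finishes the proof. ∎

Fix a region $E\subset A^c$ and work with Hilbert–Schmidt operators on $AE$. For $X\subset E$ and $O_1,O_2\in\mathcal A_E$, set
$$
\Omega=\rho_{AE}^{1/2},\qquad \chi(z)=\rho_E^{\,z}\,\rho_{AE}^{1/2-z},\qquad \Psi_X(z)=W_X(z)\chi(z),
$$
$$
\Theta_X(O_1,O_2;z)=\big\langle O_1\Omega,\;O_2\Omega-W_X(z)O_2\chi(z)\big\rangle .
$$
For $\operatorname{Re}z=\frac12$ we have $\chi\chi^*=\mathbf 1_A\otimes\rho_E$. Consequently the marginal of $\omega_X$ on $AE$ is
$$
(\omega_X)_{AE}=\int dt\,\phi_1(t)\,\Psi_X(\tfrac12+it)\Psi_X(\tfrac12+it)^*. \tag{7}
$$

**Lemma 7.** *For all $O\in\mathcal A_E$,*
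$$
\Big|\int dt\,\phi_1(t)\,\Theta_X(O,O;\tfrac12+it)\Big|\le\mathcal C\int_{\partial\mathbb S}\|W_XO\chi-O\Omega\|_2^2\,dm. \tag{8}
$$
*Moreover,*
$$
\int_{\partial\mathbb S}\|\Psi_X-\Omega\|_2^2\,dm=2\big(F(X)-F(E)\big). \tag{9}
$$

*Proof.* We first check that $\|W_XO\chi\|_2=\|O\Omega\|_2$ on $\partial\mathbb S$. For $z=it$, the operator $W_X$ is unitary and $\operatorname{Tr}_A\chi\chi^*=\rho_E$. For $z=\frac12+it$, use $\chi\chi^*=\mathbf 1_A\otimes\rho_E$ and (6). In both cases the squared norm equals $\operatorname{Tr}(O\rho_EO^*)$.

The function $f=\Theta_X(O,O;\cdot)$ is a finite linear combination of exponentials $e^{\kappa z}$ with real $\kappa$, and $f(0)=0$. By the equality of norms,
$$
\operatorname{Re}f=\tfrac12\|W_XO\chi-O\Omega\|_2^2\quad\text{on }\partial\mathbb S.
$$
So Lemma 6 applies and gives (8). For $O=\mathbf 1$,
$$
f'(0)=\operatorname{Tr}\rho_{AE}\big(\log\rho_{AE}-\log\rho_E-\log\rho_{AX}+\log\rho_X\big)=F(X)-F(E),
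$$
and the first claim of Lemma 6 gives (9). ∎

The identity (9) is a version of the interpolation argument in [24, 13, 22], with both boundary lines retained. It bounds the error of recovery by the *square root* of a conditional mutual information. The next proposition is our main estimate. It removes the square root for observables that satisfy (5).

**Proposition 8.** *Let $X,Y\subset A^c$, $K\ge1$ and $\eta\ge0$. Let $g\in\mathcal A_Y$ be self-adjoint with $\|g\|\le K$, and assume that*
$$
\|Tg\rho^{1/2}\|_2\le K\|T\rho^{1/2}\|_2+\eta\|T\|\qquad\text{for all }T\in\mathcal A_\Lambda .
$$
*Put $G=F(X\setminus Y)-F(X\cup Y)$ and $M=1+\|\log\rho_{A\cup X\cup Y}\|$. Then*
$$
|\operatorname{Tr}g(\omega_X-\rho)|\le\mathcal C\,(K^2G+\eta^2M).
$$

*Proof.* Take $E=X\cup Y$ and $X'=X\setminus Y$. Abbreviate $W=W_X$, $W'=W_{X'}$, $\Psi=\Psi_X$, $\Psi'=\Psi_{X'}$, and set
$$
\delta(z)=\|\Psi(z)-\Omega\|_2,\qquad \delta'(z)=\|\Psi'(z)-\Omega\|_2 .
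$$
By (9) and the monotonicity of $F$,
$$
\int_{\partial\mathbb S}(\delta^2+\delta'^2)\,dm\le4G. \tag{10}
$$

Expanding around $\Omega$ gives
$$
\langle\Psi,g\Psi\rangle-\langle\Omega,g\Omega\rangle=-2\operatorname{Re}\Theta_X(g,\mathbf 1;z)+\langle\Psi-\Omega,\,g(\Psi-\Omega)\rangle .
$$
Integrate this against $\phi_1$ along $z=\frac12+it$. By (7), the left side becomes $\operatorname{Tr}g(\omega_X-\rho)$. The last term contributes at most $\mathcal CKG$, by (10) and $\phi_1(t)\le\mathcal C/\cosh^2\pi t$.

By polarization, $\Theta_X(g,\mathbf 1;z)$ is a fixed linear combination of the four functions $\Theta_X(O,O;z)$ with $O=g+\zeta\mathbf 1$ and $\zeta\in\{\pm1,\pm i\}$. In view of (8), it remains to prove for these $O$ that
$$
\int_{\partial\mathbb S}\|WO\chi-O\Omega\|_2^2\,dm\le\mathcal C(K^2G+\eta^2M). \tag{11}
$$

We have $\|O\|\le2K$. For $T\in\mathcal A_{AE}$, norms computed with $\Omega$ and with $\rho^{1/2}$ agree, so the hypothesis gives
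$$
\|TO\Omega\|_2\le2K\|T\Omega\|_2+\eta\|T\|. \tag{12}
$$
The operator $O$ commutes with $W'$, since their supports are disjoint. Therefore
$$
WO\chi-O\Omega=(W-W')O\chi+O(\Psi'-\Omega),
$$
and the second summand has norm at most $2K\delta'$. We estimate the first summand on each boundary line.

*The line $z=\frac12+it$.* Let $T\in\mathcal A_E$ be the positive square root of $\operatorname{Tr}_A[(W-W')^*(W-W')]$. Then $\|T\|\le2$ by (6). Since $\chi\chi^*=\mathbf 1_A\otimes\rho_E$,
$$
\|(W-W')O\chi\|_2=\|TO\Omega\|_2,\qquad \|T\Omega\|_2=\|\Psi-\Psi'\|_2\le\delta+\delta'.
$$
So (12) gives $\|(W-W')O\chi\|_2\le2K(\delta+\delta')+\eta\|T\|$.

*The line $z=it$.* Let $T=WW'^{-1}-\mathbf 1$, so that $\|T\|\le2$. Then
$$
(W-W')O\chi=TO\Psi',\qquad T\Psi'=\Psi-\Psi'.
$$
The second identity gives $\|T\Omega\|_2\le\delta+3\delta'$. The first, together with (12), gives
$$
\|(W-W')O\chi\|_2\le\|TO\Omega\|_2+4K\delta'\le2K\delta+10K\delta'+\eta\|T\|.
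$$
Every marginal of $\rho_{AE}$ has a logarithm of norm at most $M$. Hence on this line we also have $\|T\|\le\|W-\mathbf 1\|+\|W'-\mathbf 1\|\le4M|t|$.

On all of $\partial\mathbb S$, we have now shown
$$
\|WO\chi-O\Omega\|_2\le12K(\delta+\delta')+\eta\|T\|.
$$
In addition,
$$
\int_{\partial\mathbb S}\|T\|^2\,dm\le8+\int dt\,\frac{\min\{4,16M^2t^2\}}{\pi t^2}\le\mathcal CM .
$$
With (10), these two bounds prove (11). ∎

## 5 The global Markov property

**Theorem 9.** *Let $D,q\in\mathbb N$, $b>0$ and $J\ge1$. There are constants $\mathcal C,c>0$ with the following property. For every $\Lambda$ as in Section 2, every interaction satisfying (2), every $\beta\ge1$, and every partition $\Lambda=A\sqcup B\sqcup C$ with $A$ and $C$ nonempty, the Gibbs state satisfies*
$$
I(A:C|B)\le\mathcal C\,\beta^{2(D+1)^2}\min\{|A|,|C|\}^2\,
\exp\left[-c\left(\frac{d(A,C)}{\beta^{D+2}}\right)^{\frac1{2D+2}}\right]. \tag{13}
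$$

**Remark 10.**

(i) No clustering, mixing or translation invariance is assumed. The theorem holds at phase transitions and in ordered phases.

(ii) A layer of thickness $\mathcal C\beta^{D+2}\log^{2D+2}(2\beta|A|/\epsilon)$ suffices to make the left side smaller than $\epsilon\in(0,1)$. The bound of [7] requires a thickness proportional to $\min\{|A|,|C|\}$. Beyond that thickness it decays faster than (13).

(iii) The three regions must cover $\Lambda$. Otherwise one could take $B=\emptyset$, and the mutual information does not decay in an ordered phase.

(iv) The exponential rate conjectured in [17] is not reached. The error $\eta(\ell)$ in (5) is additive, which forces us to let $\ell$ grow with $d(A,C)$. We do not claim that the exponents in (13) are optimal.

### Proofs

For $R\ge1$, put
$$
\Gamma=\{x\in\Lambda:0<d(x,A)<R\},\qquad N=|A|(6R+1)^D .
$$
At most $N$ sites lie within distance $3R$ of $A$. Given $\ell$, write $Y_x=Y_x(\ell)$. We say that $X\subset\Gamma$ *cuts* the ball $Y_x$ if this ball meets both $AX$ and its complement.

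We first combine the results of Sections 3 and 4 for a single region $X$.

**Lemma 11.** *Let $\beta\le\ell\le R$ and $X\subset\Gamma$. Assume that no ball cut by $X$ meets $A$. Then*
$$
F(X)\le\mathcal C\beta\sum_{x:\;Y_x\text{ is cut}}\big(F(X\setminus Y_x)-F(X\cup Y_x)\big)+\mathcal C\beta^2N^2e^{-c\ell/\beta}.
$$

*Proof.* By Proposition 5,
$$
F(X)\le\beta\sum_x\operatorname{Tr}\tilde h_x(\omega_X-\rho).
$$
In the spirit of [1], we localize each term on a scale that grows with its distance from $A$.

If $d(x,A)>2R$, replace $\tilde h_x$ by $g_{x,\,d(x,A)/2}$. This operator is supported outside $AX$, so it has the same expectation in $\omega_X$ and in $\rho$. By (4), these replacements change the sum by at most
$$
\mathcal C|A|\sum_{j>2R}(2j+1)^De^{-cj/\beta}\le\mathcal C|A|\beta^{D+1}e^{-cR/\beta}\le\mathcal C\beta Ne^{-c\ell/\beta}.
$$

If $d(x,A)\le2R$, replace $\tilde h_x$ by $g_{x,\ell}$, at a total cost of at most $2N\eta(\ell)$. If $Y_x$ is not cut, then $\operatorname{Tr}g_{x,\ell}(\omega_X-\rho)=0$. If $Y_x$ is cut, it is disjoint from $A$, and by (5) Proposition 8 applies with $K=2J$ and $\eta=\eta(\ell)$. The set $A\cup X\cup Y_x$ has at most $N$ sites, so $M\le\mathcal C\beta N$ by Lemma 2. Summing over the at most $N$ cut balls gives the claim. ∎

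The sum in Lemma 11 resembles the derivative of $F$ with respect to the thickness of $X$. If it were that derivative, the lemma would imply decay, as in the hole-filling method of elliptic regularity [23]. We make this precise by giving $X$ a random edge.

*Proof of Theorem 9.* By symmetry assume $|A|\le|C|$. Let $R=d(A,C)$, and define $k>0$ by
$$
R=100\cdot6^{2D}\,\beta^{D+2}k^{2D+2}.
$$
If $k<1$, then (13) follows from $F\le2|A|\log q$. So let $k\ge1$, and set
$$
\ell=\beta k,\qquad s=11\cdot6^{2D}\ell,\qquad w=sk .
$$
Then $\beta\le\ell\le w$ and $9w<R$.

*Step 1: the random region.* Let $\mathcal I\subset\Gamma$ be a maximal set of points at mutual distances greater than $w$. Each $x\in\Gamma$ is within distance $w$ of some $i(x)\in\mathcal I$. A ball of radius $3w$ is covered by $6^D$ cubes of side $w$, so it contains at most $6^D$ points of $\mathcal I$. On $\Gamma$, define
$$
\theta_i(x)=\min\big\{1,\,(3-d(x,i)/w)_+\big\},\qquad \psi_i=\theta_i\Big/\sum_{j\in\mathcal I}\theta_j .
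$$
The denominator lies between $1$ and $6^D$. The $\psi_i$ are nonnegative and sum to one, and
$$
\psi_i(x)\ge6^{-D}\ \text{ if } d(x,i)\le2w,\qquad \sum_i|\psi_i(x)-\psi_i(y)|\le4\cdot6^D\,\frac{d(x,y)}w. \tag{14}
$$

For $\xi\in\mathbb R^{\mathcal I}$, let
$$
u_\xi(x)=\sum_i\psi_i(x)\xi_i-d(x,A),\qquad X(\xi)=\{x\in\Gamma:u_\xi(x)\ge0\}.
$$
The function $F(X(\xi))$ is non-increasing in each $\xi_i$. With $e_i$ the standard basis vectors, put
$$
\Delta_i(\xi)=F\big(X(\xi-se_i)\big)-F\big(X(\xi+se_i)\big)\ge0 .
$$
Let the $\xi_i$ be independent with density $p(\,\cdot-t)$, where $p(a)=e^{-|a|/s}/(2s)$, and define
$$
\mathcal F(t)=\mathbb E_t\,F(X(\xi)).
$$
Since $X(\xi)\subset\Gamma\subset B$, we have $I(A:C|B)=F(B)\le\mathcal F(t)$ for every $t$.

*Step 2: one variable controls each cut ball.* Let $t\in[R/3,2R/3]$. Call $\xi$ *good* if $|\xi_i-t|\le w$ for all $i$. This fails with probability at most $Ne^{-k}$.

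Suppose that $\xi$ is good and that $X=X(\xi)$ cuts $Y_x$. The ball contains a point $y_1\notin AX$, and such a point satisfies $d(y_1,A)>t-w>2\ell$. Hence $Y_x$ does not meet $A$. It therefore contains a point $y_0\in X$, for which $d(y_0,A)\le t+w<R-2\ell$. Thus $Y_x\subset\Gamma$.

By (14), the function $u_\xi$ has Lipschitz constant at most $5\cdot6^D$. Since $u_\xi(y_1)<0\le u_\xi(y_0)$, it follows that $|u_\xi|\le10\cdot6^D\ell$ on $Y_x$. For $i=i(x)$, on the other hand, (14) gives $s\psi_i\ge11\cdot6^D\ell$ on $Y_x$. Therefore
$$
X(\xi-se_i)\subset X\setminus Y_x,\qquad X\cup Y_x\subset X(\xi+se_i).
$$
By monotonicity, $F(X\setminus Y_x)-F(X\cup Y_x)\le\Delta_{i(x)}(\xi)$.

Each $i$ equals $i(x)$ for at most $(2w+1)^D$ sites $x$. Use Lemma 11 for good $\xi$, and $F\le2|A|\log q$ for all other $\xi$. Taking expectations,
$$
\mathcal F(t)\le\mathcal C\beta w^D\sum_i\mathbb E_t\Delta_i+\mathcal E,\qquad \mathcal E=\mathcal C\beta^2N^2e^{-ck}. \tag{15}
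$$

*Step 3: the differential inequality.* For $\mu\in\mathbb R^{\mathcal I}$, let $f(\mu)$ be the expectation of $F(X(\xi))$ when $\xi_i$ has density $p(\,\cdot-\mu_i)$. Since $p'\in L^1$ and $F$ is bounded, $f$ is continuously differentiable. With $\mathbf t=(t,\dots,t)$ we have $\mathcal F(t)=f(\mathbf t)$.

Fix all variables except $\xi_i$. Then $F(X(\xi))$ is a non-increasing step function of $\xi_i$, whose derivative is $-\nu$ for a finite positive measure $\nu$. Consequently
$$
-\partial_if(\mathbf t+ae_i)=\mathbb E_t\int p(y-t-a)\,\nu(dy),
$$
where the expectation is over the remaining variables. For $|a|\le s$, we have $p(\,\cdot-a)\le3p$. Integrating over $a\in[-s,s]$ gives
$$
\mathbb E_t\Delta_i=f(\mathbf t-se_i)-f(\mathbf t+se_i)\le-6s\,\partial_if(\mathbf t).
$$
Sum over $i$ and insert the result into (15). On $[R/3,2R/3]$, we obtain
$$
\mathcal F(t)\le-L\,\mathcal F'(t)+\mathcal E,\qquad L=\mathcal C\beta^{D+2}k^{2D+1}.
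$$
Thus $e^{t/L}(\mathcal F(t)-\mathcal E)$ is non-increasing on this interval. Since $R/(3L)\ge ck$,
$$
I(A:C|B)\le\mathcal F(2R/3)\le\mathcal E+2|A|\log q\;e^{-ck}.
$$
Finally, $N\le\mathcal C|A|\beta^{D(D+2)}k^{D(2D+2)}$. Absorbing the powers of $k$ into the exponential gives $\mathcal E\le\mathcal C\beta^{2(D+1)^2}|A|^2e^{-ck}$, which proves (13). ∎

## 6 Consequences: recovery, entanglement and ground states

Write
$$
\varepsilon_\beta(R)=\beta^{2(D+1)^2}\exp\big[-c\,(R/\beta^{D+2})^{1/(2D+2)}\big]
$$
for the decay in (13). The first consequence is that a region of any size and shape can be rebuilt from a thin layer around it.

**Corollary 12.** *Let $A\subset\Lambda$, $R\ge1$ and $\Gamma=\{x:0<d(x,A)<R\}$. Then*
$$
\big\|(\mathcal R_\Gamma\otimes\mathrm{id})(\rho_{A^c})-\rho\big\|_1\le\mathcal C\,|A|\,\varepsilon_\beta(R)^{1/2}.
$$

*Proof.* Take $E=A^c$ in Section 4. We have $\|\Psi_\Gamma\Psi_\Gamma^*-\rho\|_1\le2\|\Psi_\Gamma-\Omega\|_2$. By (7), (9) and the Cauchy–Schwarz inequality, the left side is at most $\mathcal CF(\Gamma)^{1/2}$. Now apply Theorem 9. ∎

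The squashed entanglement $E_{\rm sq}$ of a bipartite state is half the infimum of the conditional mutual information over all extensions of that state. It bounds the distillable entanglement from above [8]. Kuwahara and Saito [17] conjectured that it decays exponentially in Gibbs states, with a polynomial prefactor. Taking $\rho$ itself as the extension gives a stretched exponential version of their conjecture.

**Corollary 13.** *For all disjoint nonempty $A,C\subset\Lambda$,*
$$
E_{\rm sq}(\rho_{AC})\le\mathcal C\min\{|A|,|C|\}^2\,\varepsilon_\beta\big(d(A,C)\big).
$$

Because all length scales in (13) are polynomial in $\beta$, the theorem also reaches ground states. Let $E_0$ be the lowest eigenvalue of $H$.

**Corollary 14.** *Assume that $\operatorname{Tr}e^{-\beta_0(H-E_0)}\le3/2$ for some $\beta_0\ge1$. Then the ground state $\rho_0$ is unique. For all disjoint nonempty $A,C\subset\Lambda$, its mutual information satisfies*
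$$
I(A:C)_{\rho_0}\le\mathcal C\beta_0^{2(D+1)^2}\min\{|A|,|C|\}^2\exp\left[-c\left(\frac{d(A,C)}{\beta_0^{D+2}}\right)^{\frac1{3D+4}}\right].
$$

*Proof.* Uniqueness follows from $3/2<2$. Assume $|A|\le|C|$, and put $n=(d(A,C)/\beta_0^{D+2})^{1/(3D+4)}$. The claim is trivial if $n<1$.

Otherwise let $\beta=n\beta_0$. The Boltzmann weights of the excited states at $\beta_0$ sum to at most $1/2$, so their $n$-th powers sum to at most $2^{-n}$. Hence $\frac12\|\rho-\rho_0\|_1\le2^{-n}$.

Let $B=\Lambda\setminus(A\cup C)$. Since $\rho_0$ is pure, $I(A:C)_{\rho_0}=I(A:C|B)_{\rho_0}$. By the Alicki–Fannes–Winter inequality [25], two states at trace distance at most $\epsilon$ have conditional entropies of $A$ that differ by at most $\mathcal C|A|\sqrt\epsilon$. Therefore
$$
I(A:C)_{\rho_0}\le I(A:C|B)_\rho+\mathcal C|A|\,2^{-n/2}.
$$
For this choice of $\beta$, the exponent in (13) equals $-cn$, and the powers of $n$ in the prefactor can be absorbed. ∎

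The hypothesis of Corollary 14 follows from a density-of-states condition of the kind introduced by Hastings [11]. Suppose that for each integer $j\ge0$, at most $|\Lambda|^{\nu j}$ eigenvalues, counted with multiplicity, lie below $E_0+(j+1)\gamma$. Then one may take $\beta_0=\max\{1,\gamma^{-1}\log(3|\Lambda|^\nu)\}$. In any dimension, the ground state of such a Hamiltonian is close in trace norm to a product across any two regions whose distance exceeds a suitable power of $\log|\Lambda|$.
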